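\documentclass[11pt]{amsart}
\usepackage[margin=28mm]{geometry}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\RS}{\widehat{\mathbb C}}
\newcommand{\T}{\mathbb R/2\pi\mathbb Z}
\newcommand{\ov}{\overline}
\newcommand{\sm}{\setminus}
\DeclareMathOperator{\Arg}{Arg}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{Wild wandering Julia components of rational maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Pilgrim and Tan proved that every wandering Julia component of a geometrically finite rational map is a point or a Jordan curve. We show that this fails for general rational maps, along entire forward orbits. We construct a rational map with a wandering Julia component all of whose iterates have infinitely many complementary components. This solves the existence problem for wandering Julia components of complex type. The same map has wandering Julia components whose iterates are indecomposable continua with one, respectively two, complementary components.
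\end{abstract}

\maketitle

\section{Introduction}

A \emph{Julia component} of a rational map $f$ is a connected component $X$ of its Julia set. It is \emph{wandering} if the components $f^n(X)$, $n\ge0$, are pairwise distinct. A \emph{hole} of a continuum $X\subset\RS$ is a component of $\RS\sm X$. The following is known about wandering Julia components.

\begin{itemize}
\item They can be Jordan curves (McMullen \cite{Mc}).
\item For geometrically finite maps they are points or Jordan curves (Pilgrim and Tan \cite{PT}).
\item For polynomials they are points. This is the Branner--Hubbard conjecture, proved by Kozlovski and van Strien \cite{KS} and by Qiu and Yin \cite{QY}.
\item For any rational map, those that meet the boundary of a Fatou component are points (Zeng \cite{Z}, after Gao, Xu and Yang \cite{GXY}).
\item They eventually have at most two holes if $\deg f=3$ (Cui, Peng and Yang \cite{CPY}). The same holds if at most one wandering component with connected complement contains critical values (Cui, Peng and Tan \cite{CPT}).
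\end{itemize}

Cui and Peng \cite[\S1]{CP} ask whether the theorem of Pilgrim and Tan holds for all rational maps. A critical value on a wandering curve only affects a finite part of each orbit, so the real question concerns the tail of the orbit. It has three parts; compare \cite[\S1]{GXY}. Must a wandering component with one hole be a point? If all its iterates have two holes, must they eventually be Jordan curves? Can it be of \emph{complex type}, meaning that all its iterates have at least three holes? We settle all three.

A continuum is \emph{indecomposable} if it has more than one point and is not the union of two proper subcontinua. Such a continuum is not locally connected.

\begin{theorem}\label{main}
For every $d\ge82$ there is a rational map $f$ of degree $d$ that has a wandering Julia component $X$ of each of the following kinds.
\begin{enumerate}
\item[(a)] For all $n\ge0$, $f^n(X)$ is an indecomposable continuum with exactly one hole.
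\item[(b)] For all $n\ge0$, $f^n(X)$ is an indecomposable continuum with exactly two holes.
\item[(c)] For all $n\ge0$, $f^n(X)$ has infinitely many holes.
\end{enumerate}
\end{theorem}

By (c), wandering components of complex type exist. By (a), the theorems of \cite{KS,QY,Z} do not extend to all wandering components with connected complement. Evdoridou, Mart\'i-Pete and Rempe \cite{EMR} record as open whether the Julia set of a rational map can contain a non-degenerate wandering continuum that is neither an arc nor a Jordan curve. Each part of the theorem provides one.

The theorem of Pilgrim and Tan also says that only finitely many \emph{periodic} components are neither points nor Jordan curves. We do not decide whether that statement holds in general.

\subsection*{Outline}
In Section \ref{s:spiral} we find a quadratic polynomial $P$ whose basin of infinity $\Omega$ winds unboundedly around two points of the filled Julia set. We use iterated satellite bifurcations, following Douady, Hubbard and S\o rensen. S\o rensen \cite{So} observed that such Julia sets resemble a topologist's spiral; we prove the precise statement that we need.

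In Sections \ref{s:model} and \ref{s:cells} we embed $P$ in a map built from concentric annuli, as in \cite{Mc}. This map has an inverse branch that sends $\Omega$ univalently onto an infinite spiral inside $\Omega$. Such a spiral does not shrink when it is pulled back by $P$, because an infinite winding number stays infinite when it is halved. This gives (a) and (b) in Section \ref{s:indec}.

The spirals are also long enough to capture two critical values that lie far apart. In Section \ref{s:complex} we perturb two pairs of critical values alternately, each pair creating the spiral that captures the other. This gives (c). The alternation is inspired by the constructions of wandering branch points for cubic polynomials by Blokh and Oversteegen \cite{BO} and by Buff, Canela and Roesch \cite{BCR}.

\section{Topological preliminaries}

The preimage of a continuum under a rational map has finitely many components, and each maps onto the continuum \cite[\S5.7]{Be}. In particular, Julia components map onto Julia components.

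\begin{lemma}\label{forward}
Let $X$ be a Julia component of $f$. Then $f(X)$ has at most as many holes as $X$. If $X$ is indecomposable, so is $f(X)$.
\end{lemma}

\begin{proof}
The set $f^{-1}(f(X))\sm X$ is compact. Removing a large closed Jordan disc from each of finitely many holes of $X$, we get a neighbourhood $N$ of $X$ that avoids this set and meets each hole $U$ of $X$ in a connected set. Each $f(N\cap U)$ lies in a single hole of $f(X)$. The neighbourhood $f(N)$ of $f(X)$ meets every hole of $f(X)$. This proves the first claim.

Suppose $f(X)$ is the union of continua $C$ and $C'$. Then $X$ is a finite union of components of $f^{-1}(C)$ and $f^{-1}(C')$. Proper subcontinua of an indecomposable continuum are nowhere dense in it \cite{Na}. So one of these components is $X$, and $C$ or $C'$ equals $f(X)$. Finally, $f(X)$ is not a point because $f$ is finite-to-one.
\end{proof}

A continuum in an open annulus $A\subset\RS$ is \emph{essential} if it separates the two components of $\RS\sm A$. Its holes that are contained in $A$ are its \emph{side holes}.

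\begin{lemma}\label{cover}
Let $\pi:A'\to A$ be a covering of annuli of finite degree $m$, and let $X\subset A$ be an essential continuum. Then $\pi^{-1}(X)$ is an essential continuum, and each side hole of $X$ lifts to $m$ side holes of $\pi^{-1}(X)$.
\end{lemma}

\begin{proof}
Every connected open neighbourhood of $X$ in $A$ contains a loop generating $\pi_1(A)$, so its preimage is connected. Hence $\pi^{-1}(X)$ is connected. A path that joins the ends of $A'$ and avoids $\pi^{-1}(X)$ would project to a path that joins the ends of $A$ and avoids $X$. The last claim holds because a side hole is simply connected and has its boundary in $X$.
\end{proof}

\section{A quadratic basin that spirals}\label{s:spiral}

Let $p_c(z)=z^2+c$, with $c$ in the Mandelbrot set $M$. Let $K_c$ be the filled Julia set and $\Omega_c=\RS\sm K_c$. Let $\varphi_c:\Omega_c\to\{1<|u|\le\infty\}$ be the B\"ottcher map and $\psi_c$ its inverse. For $v\ne v'$ put
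\[
J_{v,v'}(w)=\frac{v+v'}2+\frac{v'-v}4\Bigl(w+\frac1w\Bigr).
\]
This map has degree two, and its critical values are $v$ and $v'$.

Let $b\in K_c\sm\{c\}$. On $\Omega_c$ define $s(z)=\sqrt{(z-b)/(z-c)}$ with $s(\infty)=1$, and note that $s\ne-1$. The branch of $J_{c,b}^{-1}$ on $\Omega_c$ that fixes $\infty$ is
\[
\zeta=\frac{1+s}{1-s}=\frac{(z-c)(1+s)^2}{b-c}.
\]
In this section all logarithms are normalized to vanish at $\infty$. Up to an additive constant, the harmonic function
\[
W_{c,b}(z)=\im\log\frac{z-c}{\varphi_c(z)}+2\im\log\frac{1+s(z)}2
\]
is a branch of $\arg(\zeta/\varphi_c)$ on $\Omega_c$.

\begin{theorem}\label{spiral}
There are $c\in M$ and $b\in K_c\sm\{c\}$ such that $W_{c,b}$ is unbounded.
\end{theorem}

\subsection{Winding of periodic rays}
Let the angle $\theta$ have period $m$ under doubling. The ray of angle $\theta$ lands at a repelling or parabolic point $x$, so $x\ne c$. Define
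\[
\omega_c(\theta)=\lim_{r\downarrow1}\,\im\log\frac{\psi_c(re^{2\pi i\theta})-c}{re^{2\pi i\theta}},
\]
and
\[
\ov\omega_c(\theta)=\frac1m\sum_{j=0}^{m-1}\omega_c(2^j\theta),\qquad
\chi_c(\theta)=\frac1m\log|(p_c^m)'(x)|.
\]

\begin{lemma}\label{pair}
If the periodic ray of angle $\theta$ lands at $b$, then $W_{c,b}\to\omega_c(\theta)$ along it.
\end{lemma}

\begin{proof}
We must show that the change of $\arg(1+s)$ along the ray is zero. Parametrize the closed ray injectively by $\gamma:[0,1]\to\RS$, with $\gamma(0)=\infty$, and put $\xi=1/(\gamma-c)$. For $0<\tau\le1$ let
\[
s_\tau(t)=\sqrt{1-\xi(t\tau)/\xi(\tau)},\qquad 0\le t\le1,\quad s_\tau(0)=1.
\]
Since $\xi$ is injective and $\xi(0)=0$, this is a continuous family of paths from $1$ to $0$ in $\C\sm\{-1\}$. We have $s_1=s\circ\gamma$. For small $\tau$ the function $|\xi|$ is increasing on $[0,\tau]$, so $\re s_\tau\ge0$. Along such a path the change of $\arg(1+s_\tau)$ is zero.
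\end{proof}

The next lemma is a form of the Pommerenke--Levin--Yoccoz inequality.

\begin{lemma}\label{average}
$\ov\omega_c(\theta)^2\le8\chi_c(\theta)\log2$.
\end{lemma}

\begin{proof}
Write $\psi=\psi_c$ and $\ell(u)=\log(\psi(u)/u)$. From $\psi(u^2)=\psi(u)^2+c$ we get
\[
\log\frac{\psi(u^2)-c}{u^2}=2\ell(u),\qquad \log\psi'(u^2)-\log\psi'(u)=\ell(u).
\]
By the first identity, the mean of the radial limits of $\ell$ over the cycle of $\theta$ is
\[
\ov\ell=\chi_c(\theta)-\log2+\tfrac i2\,\ov\omega_c(\theta).
\]
Put $u_k=\exp(2^{-km}+2\pi i\theta)$. Summing the second identity gives
\[
\frac{\log\psi'(u_0)-\log\psi'(u_k)}{km}=\frac1{km}\sum_{j=0}^{km-1}\ell\bigl(u_k^{2^j}\bigr)\longrightarrow\ov\ell .
\]
Goluzin's inequality \cite[Ch.~3]{Po} says that $|\log\psi'(u)|\le-\log(1-|u|^{-2})$ for every univalent $\psi(u)=u+O(1)$ on $|u|>1$. So $|\log\psi'(u_k)|\le km\log2+O(1)$. Hence $|\ov\ell|\le\log2$, which implies the lemma.
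\end{proof}

\subsection{Each satellite adds one turn}
Let $H$ be a hyperbolic component of $M$ of period $n\ge2$, with root $c_0$. Let $0<\theta^-<\theta^+<1$ be the angles of the two parameter rays landing at $c_0$. They have period $n$ and bound the open \emph{wake} of $H$. We use the following standard facts \cite{DH,Do,Mi,Sc}.

\begin{enumerate}
\item[(M1)] The multiplier map extends to a homeomorphism $\ov H\to\ov{\mathbb D}$ sending $c_0$ to $1$, and $\ov H\sm\{c_0\}$ lies in the wake. For $c$ in the wake or $c=c_0$, the dynamic rays $\theta^\pm$ land at a common point $y(c)$ that depends continuously on $c$. It is parabolic at $c_0$ and repelling in the wake. Over the wake, the closed rays $2^j\theta^\pm$ move continuously.

\item[(M2)] The open sector $S(c)$ between these two rays that corresponds to the angles $(\theta^-,\theta^+)$ contains $c$. It meets none of the rays $2^j\theta^\pm$. For $c\in H$, the Fatou component $U\ni c$ is a Jordan domain, $y(c)$ is the only fixed point of $p_c^n$ on $\partial U$, and $p_c^j(U)\cap S(c)=\emptyset$ for $0<j<n$. The attracting point $z(c)\in U$ extends continuously to $\ov H$, with $z(c_0)=y(c_0)$.

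\item[(M3)] The point $c_q\in\partial H$ with multiplier $e^{2\pi i/q}$, $q\ge2$, is the root of a component $H_q$ of period $nq$. Write $\theta^-=0.\ov{\mathsf m}$ and $\theta^+=0.\ov{\mathsf p}$ with binary words $\mathsf m,\mathsf p$ of length $n$. Then the angles of $H_q$ are
\[
\theta_q^-=0.\ov{\mathsf m^{q-1}\mathsf p},\qquad \theta_q^+=0.\ov{\mathsf m^{q-2}\mathsf p\,\mathsf m}.
\]
For $c\in\ov{H_q}$ the $q$ rays $2^{nk}\theta_q^+$ land at a common point $y_q(c)$, and $y_q(c_q)=z(c_q)$.
\end{enumerate}

Let $\Arg_c(x)$ be the branch of $\arg(x-c)$ on $\C\sm S(c)$ that tends to $2\pi\theta$ at infinity along the ray $\theta$, for $\theta\in[\theta^+-1,\theta^-]$. Over the wake it is jointly continuous in $(c,x)$. If a periodic ray lands at $x$ and its angle is represented by $\theta\in[\theta^+-1,\theta^-]$, then
\begin{equation}\label{Arg}
\omega_c(\theta)=\Arg_c(x)-2\pi\theta .
\end{equation}
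The function $y(c)-c$ is continuous and non-zero on the closed disc $\ov H$. Therefore the limit
\[
\omega(H)=\lim\omega_c(\theta^-)\qquad(c\to c_0,\ c\in\ov H\sm\{c_0\})
\]
exists. For the same reason the functions
\[
\delta_j(c)=\Arg_c\bigl(p_c^j(z(c))\bigr)-\Arg_c\bigl(p_c^j(y(c))\bigr),\qquad0<j<n,
\]
on $\ov H\sm\{c_0\}$ have limits at $c_0$.

\begin{lemma}\label{delta}
The limit of each $\delta_j$ at $c_0$ is zero.
\end{lemma}

\begin{proof}
Let $c\in H$ have real multiplier $\mu\in(0,1)$, and let $\mu\to1$. A Riemann map conjugates $p_c^n|\ov U$ to $B(x)=x(x+\mu)/(1+\mu x)$. The segment $[0,1]$ corresponds to an arc $I_c\subset\ov U$ from $z(c)$ to $y(c)$. For $0\le x<1$,
\[
\left|\frac{x-B(x)}{1-xB(x)}\right|=\frac{(1-\mu)x}{1+x+x^2+\mu x}\le1-\mu .
\]
Since $U\subset\{|z|<2\}$, the Schwarz--Pick lemma gives $|p_c^n(z)-z|\le4(1-\mu)$ on $I_c$. The map $p_{c_0}^n$ has finitely many fixed points, so the connected set $I_c$ shrinks to $y(c_0)$. Thus the path $p_c^j(I_c)\subset\C\sm S(c)$ shrinks to the point $p_{c_0}^j(y(c_0))\ne c_0$. The change of $\Arg_c$ along it tends to zero.
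\end{proof}

\begin{proposition}\label{turn}
As $q\to\infty$, both $\omega_{c_q}(\theta_q^-)$ and $\omega(H_q)$ tend to $\omega(H)-2\pi$.
\end{proposition}

\begin{proof}
For $0<j<n$ the point $p_{c_q}^j(z(c_q))$ is not in $S(c_q)$. Being indifferent, it is not on $\partial S(c_q)$ either. So for $c\in\ov{H_q}$ near $c_q$ we have $p_c^j(y_q(c))\notin\ov{S(c)}$, and the function
\[
\delta_j^q(c)=\Arg_c\bigl(p_c^j(y_q(c))\bigr)-\Arg_c\bigl(p_c^j(y(c))\bigr)
\]
is continuous, with value $\delta_j(c_q)$ at $c_q$. By continuity and Lemma \ref{delta}, we can choose neighbourhoods $\mathcal U_q$ of $c_q$ in $\ov{H_q}$ such that, uniformly for $c\in\mathcal U_q$ as $q\to\infty$,
\begin{equation}\label{small}
\delta_j^q(c)\to0,\qquad\chi_c(\theta^-)\to0,\qquad\chi_c(\theta_q^-)\to0,\qquad\omega_c(\theta^-)\to\omega(H).
\end{equation}

Let $c\in\mathcal U_q$, and let $t_k=2^{nk}\theta_q^+\bmod1$ for $0\le k<q$. Then $t_{q-1}=\theta_q^-$. For $k\le q-2$ we have $t_k\in[\theta_q^+,1)$, and $t_k$ is within $2^{-n(q-2-k)}$ of both $\theta^-$ and $\theta_q^-$. Applying \eqref{Arg} to the component $H_q$ and the representatives $t_k-1$ and $\theta_q^-$, we get
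\[
\omega_c(t_k)=\omega_c(\theta_q^-)+2\pi-2\pi(t_k-\theta_q^-)\qquad(k\le q-2).
\]
Therefore
\begin{equation}\label{mean0}
\frac1q\sum_{k=0}^{q-1}\omega_c(t_k)=\omega_c(\theta_q^-)+2\pi+O(1/q).
\end{equation}

Now let $0<j<n$. The angles $2^jt_k$ and $2^j\theta^-$ have representatives in $[\theta^+-1,\theta^-]$. These differ by at most $1$. They differ by at most $2^n2^{-n(q-2-k)}$ whenever this number is less than $\theta^+-\theta^-$. So the sum of the differences over $k$ is bounded independently of $q$. Applying \eqref{Arg} to $H$, we get
\begin{equation}\label{meanj}
\frac1q\sum_{k=0}^{q-1}\omega_c(2^jt_k)=\omega_c(2^j\theta^-)+\delta_j^q(c)+O(1/q).
\end{equation}
Adding \eqref{mean0} and the equations \eqref{meanj} gives
\[
n\,\ov\omega_c(\theta_q^-)-n\,\ov\omega_c(\theta^-)=\omega_c(\theta_q^-)+2\pi-\omega_c(\theta^-)+\sum_{j=1}^{n-1}\delta_j^q(c)+O(1/q).
\]
The left side tends to zero by Lemma \ref{average} and \eqref{small}. Hence $\omega_c(\theta_q^-)\to\omega(H)-2\pi$ uniformly on $\mathcal U_q$. This gives both claims.
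\end{proof}

\begin{proof}[Proof of Theorem \ref{spiral}]
Let $\mathcal M=\{(c,b):c\in M,\ b\in K_c,\ b\ne c\}$, a locally compact space. For fixed $u$, the number $W_{c,b}(\psi_c(u))$ is continuous on $\mathcal M$. So for each real $t$ the condition $\inf W_{c,b}<t$ is open.

To a component $H$ as above associate the point $P_H=(c_0,y(c_0))\in\mathcal M$. By (M2) and (M3), $P_{H_q}\to P_H$ as $q\to\infty$. By Proposition \ref{turn} and Lemma \ref{pair}, for large $q$ we have
\[
\omega(H_q)<\omega(H)-1,\qquad\text{and}\qquad\inf W<\omega(H)-1\ \text{ at }P_{H_q}.
\]
Start with the component $H^0$ of period two and a compact neighbourhood $\mathcal N_0$ of $P_{H^0}$. Inductively choose a satellite $H^j$ of $H^{j-1}$ with $\omega(H^j)<\omega(H^0)-j$, and a compact neighbourhood $\mathcal N_j\subset\mathcal N_{j-1}$ of $P_{H^j}$ on which $\inf W<\omega(H^0)-j$. Any point of $\bigcap\mathcal N_j$ has the required property.
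\end{proof}

\section{A family of rational maps}\label{s:model}

Fix $(c,b)$ as in Theorem \ref{spiral}. Write $P,K,\Omega,\varphi$ for $p_c,K_c,\Omega_c,\varphi_c$, and put $G=\log|\varphi|$. From now on a \emph{ray} is an external ray of $P$.

\subsection{A spiral preimage of $\Omega$}
The ray $\gamma_0$ of angle $0$ lands at a point $\beta\in K$. Along it $\zeta$ tends to a point $\kappa\in J_{c,b}^{-1}(\beta)\subset\C^*$. Define
\[
Q(w)=\frac{\kappa w^2}{4(w-1)},\qquad R=J_{c,b}\circ Q.
\]
The map $R$ has degree four. It has a double pole at $0$ and simple poles at $1$ and $\infty$.

The critical values $Q(0)=0$ and $Q(2)=\kappa$ are not in the simply connected domain $\zeta(\Omega)$. So $Q^{-1}\circ\zeta$ has two univalent branches $w_1,w_2$ on $\Omega$. They have disjoint images, and we label them so that $w_1(\infty)=\infty$ and $w_2(\infty)=1$. Both are inverse branches of $R$. Both images avoid a neighbourhood of $0$, because $\zeta(\Omega)$ does. Since $w_1(\Omega)$ is a neighbourhood of $\infty$, we have $w_2(\Omega)\Subset\C^*$.

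\begin{lemma}\label{w}
The harmonic functions $\arg(w_1/\varphi)$ and $\arg w_2$ are unbounded on $\Omega$.
\end{lemma}

\begin{proof}
On the simply connected domain $\Omega_0=\Omega\sm\ov{\gamma_0}$, the function $\arg\varphi$ is bounded. So $\arg\zeta$ is unbounded there, by Theorem \ref{spiral}.

The closure of $w_1(\gamma_0)\cup w_2(\gamma_0)$ is an arc $\gamma$ from $\infty$ through $2$ to $1$. It is disjoint from both $w_i(\Omega_0)$. It is a regular analytic arc near both endpoints, so $\arg(w-1)$ is bounded along it. Its lifts under $w=1+e^t$ are therefore disjoint curves from $\re t=-\infty$ to $\re t=+\infty$, each contained in a horizontal strip. A lift of $\RS\sm\gamma$ lies between two consecutive ones. Hence $\arg(w_i-1)$ is bounded on $\Omega_0$. The identity
\[
2\arg w_i=\arg\zeta+\arg(w_i-1)+\mathrm{const}
\]
now shows that $\arg w_1$ and $\arg w_2$ are unbounded on $\Omega_0$.
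\end{proof}

\subsection{The model}
Fix a branch of $w_2^{1/10}$ on $\Omega$. Fix $C_0>1$ such that its image lies in $\{1/C_0<|z|<C_0\}$ and has diameter greater than $1/C_0$. For a large number $\rho$ put
\[
V=\{|z|<\rho\},\qquad r_0=\rho^{0.6},\quad r_1=\rho^{0.8},\quad r_2=\rho^{0.9}.
\]
Our parameter space is the bounded open set
\[
\Lambda=\bigl\{\lambda=(v_1,v_1',v_2,v_2')\in\C^4:\ |v_i|,|v_i'|<C_0r_0,\ \ |v_i-v_i'|>r_0/C_0\bigr\}.
\]
For $\lambda\in\Lambda$ define
\[
F_0(z)=R\bigl((z/r_0)^{10}\bigr),\qquad F_i(z)=J_{v_i,v_i'}\bigl((z/r_i)^{10}\bigr)\quad(i=1,2).
\]
For $i=1,2$, the finite critical values of $F_i$ are $v_i$ and $v_i'$.

Let $(\tau_1,\tau_2,\tau_3)=(6/11,\,0.73,\,0.85)$ and $\varepsilon=0.001$. The three \emph{gaps} are the annuli $\rho^{\tau_i-\varepsilon}\le|z|\le\rho^{\tau_i+\varepsilon}$. They cut $V$ into four open \emph{zones}. From the inside out, these are a disc $Z$ and annuli $A_0,A_1,A_2$. We also put
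\[
A=\{\rho^{\tau_1}\le|z|\le\rho\}\supset A_0\cup A_1\cup A_2 .
\]

\begin{proposition}\label{model}
If $\rho$ is large enough, the following hold for all $\lambda\in\Lambda$ and $d\ge82$.
\begin{enumerate}
\item[(i)] $P^{-1}(\ov V)\subset Z$, and $F_i^{-1}(\ov V)\subset A_i$ for $i=0,1,2$.
\item[(ii)] There is a map $F=F_\lambda:\RS\to\RS$, equal to $P$ on $Z$ and to $F_i$ on $A_i$, that is quasiconformally conjugate to a rational map of degree $d$. The point $\infty$ is an attracting fixed point of $F$, and its basin contains the gaps and $\partial V$.
\end{enumerate}
\end{proposition}

\begin{proof}
All implied constants below are independent of $\rho$ and $\lambda$. Up to constant factors, $|z|\le\rho^{0.5}$ on $P^{-1}(\ov V)$. Likewise $|z|$ lies in
\[
[\rho^{0.55},\rho^{0.7}],\qquad[\rho^{0.76},\rho^{0.84}],\qquad[\rho^{0.86},\rho^{0.94}]
\]
on $F_i^{-1}(\ov V)$ for $i=0,1,2$ respectively. This proves (i).

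For a given gap, let $F_-$ and $F_+$ be the maps assigned to the zones just inside and just outside it. On a slightly larger annulus, each of them is a non-constant monomial times $1+o(1)$ as $\rho\to\infty$. At $|z|=\rho^t$ their sizes are, up to constant factors, as follows.
\[
\begin{array}{c|ccc}
 &\text{first gap}&\text{second gap}&\text{third gap}\\ \hline
|F_-|&\rho^{2t}&\rho^{10t-6}&\rho^{10t-7.4}\\
|F_+|&\rho^{12-20t}&\rho^{8.6-10t}&\rho^{9.6-10t}
\end{array}
\]
In each column the two exponents agree at $t=\tau_i$ and exceed $1.07$ throughout the gap.

Write the gap as $r\le|z|\le r'$. Fix a smooth function $\eta:\mathbb R\to[0,1]$ with $\eta=0$ on $(-\infty,1]$ and $\eta=1$ on $[2,\infty)$. Define $F$ on the gap by
\[
\frac1{F(z)}=\frac{\eta(r'/|z|)}{F_-(z)}+\frac{\eta(|z|/r)}{F_+(z)}.
\]
Then $|F|>2\rho$ on the gap, and $F$ is meromorphic for $2r<|z|<r'/2$. On $r\le|z|\le2r$ we have $F_-/F_+=o(1)$. So there $F=F_-\cdot(1+o(1))$, where the error is small in the $C^1$ norm with respect to $\log z$. Hence $F$ is quasiregular on this annulus. The annulus $r'/2\le|z|\le r'$ is treated in the same way.

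Put $F=F_2$ outside $V$, where $|F_2(z)|>2|z|$. We obtain a quasiregular map of the sphere. Counting zeros by (i), its degree is $2+40+20+20=82$. If $d>82$, add to $F$ the term $\delta(z-3\rho/2)^{82-d}$, multiplied by a cutoff function that equals $1$ near $3\rho/2$ and has small support. For small $\delta\ne0$ the result is quasiregular of degree $d$, and $|F|>2\rho$ wherever it is not holomorphic.

The set $\{|z|>2\rho\}$ is forward invariant and attracted to $\infty$, and $F$ is holomorphic on it. So every orbit meets the non-holomorphic set at most once. By Shishikura's surgery principle \cite[Lemma 1]{Sh}, $F$ is quasiconformally conjugate to a rational map.
\end{proof}

Fix such a $\rho$. We take it so large that $\{r_0/C_0\le|z|\le C_0r_0\}\subset A_0$, that $A\subset\Omega$, and that on $A$
\begin{equation}\label{onA}
\tfrac12\log\rho\le G\le2\log\rho,\qquad|\log(\varphi(z)/z)|\le\tfrac1{10}.
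\end{equation}
The statements of Theorem \ref{main} are invariant under topological conjugacy. So we work with $F$ and speak of its Julia components.

\begin{lemma}\label{recognize}
Let $X$ be a continuum whose orbit stays in the zones. Suppose that the orbit visits $A$ infinitely often and also spends arbitrarily long stretches of time in $Z$. Then $X$ lies in a wandering Julia component, and the iterates of that component avoid $K\cup\partial V$.
\end{lemma}

\begin{proof}
Let $\mathcal K$ be the complement of the basin of $\infty$, and let $\widehat X$ be its component containing $X$. The iterates of $\widehat X$ avoid the gaps and $\partial V$, so they visit the same zones as those of $X$. This itinerary is not eventually periodic. Hence the iterates of $\widehat X$ lie in distinct components of $\mathcal K$. They avoid $K$, whose points stay in $Z$ forever.

A Fatou component meeting $\widehat X$ would be contained in $\widehat X$ and would wander, contrary to Sullivan's theorem \cite{Su}. So $\widehat X$ lies in the Julia set $\partial\mathcal K$, and is a component of it.
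\end{proof}

\section{Spiral cells}\label{s:cells}

A \emph{branch} is a univalent map $\Gamma$ from a subdomain of $\Omega$ into $V$ with the following property: for some $n\ge1$ we have $F^n\circ\Gamma=\mathrm{id}$, and the image of $F^i\circ\Gamma$ lies in a zone for $0\le i<n$. A composition of branches, when defined, is a branch. A \emph{cell} is a branch defined on all of $\Omega$.

A cell $\Xi$ is \emph{spiral} if $\Xi(\Omega)\subset P^{-k}(A)$ for some $k\ge0$ and $\arg\varphi$ is unbounded on the simply connected domain $\Xi(\Omega)$. By Lemma \ref{w} and \eqref{onA},
\[
\Phi=r_0\,w_2^{1/10}:\Omega\to A_0
\]
is a spiral cell. It does not depend on $\lambda$.

For a spiral cell $\Xi$, let $\Xi^{[k]}$ denote a lift of $\Xi$ under the covering $P^k$ of $\Omega\sm\{\infty\}$. Since $\varphi\circ P=\varphi^2$, the map $\Xi^{[k]}$ is again a spiral cell. We fix the lifts $\Phi^{[k]}$ once and for all.

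A \emph{$k$-girdle} is a subset of $P^{-k}(A)$ that meets every ray. A \emph{$k$-segment} is the intersection of a ray with $P^{-k}(A)$.

Let $D\subset P^{-k}(A)$ be the image of a spiral cell. Then $D$ meets every ray. On each ray, the point of $\ov D$ where $G$ is largest is called a \emph{visible point} of $D$. The visible points lie in $\partial D$ and form a $k$-girdle.

\begin{lemma}\label{girdle}
For each $k$ let $Y_k$ be an arbitrary $k$-girdle.
\begin{enumerate}
\item[(i)] If $g:\Omega\to\C$ is bounded and univalent, then every point of $\partial g(\Omega)$ is the limit of a sequence $g(z_k)$ with $z_k\in Y_k$.
\item[(ii)] Let $h$ be $\arg(w_1/\varphi)$, or $\arg(\varphi\circ\Xi)$ for a spiral cell $\Xi$. Then the oscillation of $h$ on $Y_k$ tends to infinity.
\item[(iii)] Let $\pi$ be a finite holomorphic covering from a bounded plane domain onto $\Omega$ or onto $\Omega\cap V$. Then the diameters of the lifts of $k$-segments tend to zero uniformly as $k\to\infty$.
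\end{enumerate}
\end{lemma}

\begin{proof}
(i) Accessible points are dense in $\partial g(\Omega)$. By Lindel\"of's theorem, each of them is the limit of $g$ along some ray. Every $Y_k$ meets this ray, at a potential that tends to zero.

(ii) By the maximum principle, the oscillation of $h$ on $\{G=t\}$ equals its oscillation on $\{G\ge t\}$. This tends to infinity as $t\to0$. Let $g$ be $w_1$ or $\varphi\circ\Xi$, viewed as a function of $u=\varphi(z)$. It is univalent and omits $0$, so Koebe's one-quarter theorem gives $|g'(u)/g(u)|\le4/(|u|-1)$. By \eqref{onA}, the oscillation of $h$ on a $k$-segment is then bounded independently of the segment and of $k$. Every $k$-segment meets both $Y_k$ and $\{G=\frac34\,2^{-k}\log\rho\}$, and the claim follows.

(iii) The lifts have bounded hyperbolic length and tend to the boundary of the domain.
\end{proof}

A \emph{standard disc} is a closed Jordan disc $N=\{t\le G\le\infty\}\subset\Omega$ with $t>0$. The next lemma shows that a well-placed pair of critical values creates new spiral cells.

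\begin{lemma}\label{fold}
Let $\Xi$ be a spiral cell with image $D$, and let $x\ne x'$ be visible points of $D$. Let $\Gamma$ be a branch defined near a standard disc $N$ whose interior contains $\ov D$. Suppose that $\Gamma(x)=v_i$ and $\Gamma(x')=v_i'$, where $i\in\{1,2\}$. Then every holomorphic $L:\Omega\to\C^*$ with $F_i\circ L=\Gamma\circ\Xi$ is a spiral cell with image in $A_i$.
\end{lemma}

\begin{proof}
By Proposition \ref{model}(i), $L$ is a cell with image in $A_i$. By \eqref{onA} it suffices to show that $\arg L$ is unbounded.

Use the coordinate $u=1/\varphi$, in which $N$ is a round disc centred at $0$. Let $u_1,u_2$ be the coordinates of $x,x'$. By visibility, the arc $\sigma=[u_1,0]\cup[0,u_2]$ is disjoint from $D$. Moreover, the radial segment from any point of $D$ outward to $\partial N$ is disjoint from $\sigma$.

The arc $\Gamma(\sigma)\subset\C$ joins the critical values of $J=J_{v_i,v_i'}$. Its preimage under $J$ is a Jordan curve separating $0$ from $\infty$, and $J$ maps each side conformally onto $\RS\sm\Gamma(\sigma)$. So $(L/r_i)^{10}=w\circ\Xi$, where $w$ is one of the two branches of $J^{-1}\circ\Gamma$ on $N\sm\sigma$. Along loops in $N\sm\sigma$, the changes of $\arg w$ and $\arg u$ agree up to a fixed sign. Also
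\[
\Bigl|\frac{dw}w\Bigr|=\frac{|d\Gamma|}{|\Gamma-v_i|^{1/2}\,|\Gamma-v_i'|^{1/2}}\le\frac{C\,|du|}{|u-u_1|^{1/2}\,|u-u_2|^{1/2}} .
\]
So the changes of $\arg w$ along radial segments in $N\sm\sigma$, and along arcs of $\partial N$, are uniformly bounded.

Any path in $D$ can be closed up in $N\sm\sigma$ by two outward radial segments and an arc of $\partial N$. Hence $\Delta\arg w=\pm\Delta\arg u+O(1)$ along all paths in $D$. Since $\arg u$ is unbounded on $D$, so is $\arg w$.
\end{proof}

\section{Indecomposable components}\label{s:indec}

In this section $\lambda\in\Lambda$ is arbitrary. We use the following criterion.

\begin{lemma}\label{criterion}
Let $X$ be a continuum. Let $\vartheta_j:X\to\T$, $j\ge1$, be continuous maps whose fibres have diameter at most $1/j$. Suppose that whenever $X$ is the union of two subcontinua, each $\vartheta_j$ maps one of them onto the circle. Then $X$ is indecomposable.
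\end{lemma}

\begin{proof}
The set $X$ maps onto the circle, so it is not a point. If $X$ is the union of two subcontinua, one of them is $1/j$-dense in $X$ for infinitely many $j$. So it equals $X$.
\end{proof}

\begin{proposition}\label{one}
$F_\lambda$ has a Julia component as in Theorem \ref{main}(a).
\end{proposition}

\begin{proof}
We choose integers $1=k_1<k_2<\cdots$ and put
\[
\Gamma_j=\Phi^{[k_1]}\circ\cdots\circ\Phi^{[k_j]},\qquad D_j=\Gamma_j(\Omega).
\]
Given $k_1,\dots,k_j$, use Lemma \ref{girdle} to choose $k_{j+1}$ so large that
\begin{enumerate}
\item $\arg(\varphi\circ\Phi^{[k_j]})$ has oscillation at least $4\pi$ on every $k_{j+1}$-girdle;
\item $\Gamma_j$ maps every $k_{j+1}$-segment to a set of diameter at most $1/j$.
\end{enumerate}

The $D_j$ are simply connected and $D_{j+1}\Subset D_j$. So $X=\bigcap D_j$ is a continuum with one hole. Its orbit spends $k_1$ steps in $Z$, one step in $A_0$, then $k_2$ steps in $Z$, and so on. By Lemma \ref{recognize}, $X$ lies in a wandering Julia component. That component avoids each $\partial D_j$, because an iterate of $F$ maps $\partial D_j$ into $K$. Hence it equals $X$.

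For $m>j$ consider the continuum $Y_j^m=\Gamma_j^{-1}(\ov{D_m})$. For $m=j+1$ it is a $k_{j+1}$-girdle. For $m>j+1$ we have $Y_j^m=\Phi^{[k_{j+1}]}(Y_{j+1}^m)$. So by (1) and downward induction on $j$, every $Y_j^m$ is a $k_{j+1}$-girdle. By compactness, $Y_j=\Gamma_j^{-1}(X)$ is one too. Applying (1) again, a continuous branch of $\arg\varphi$ has oscillation at least $4\pi$ on $Y_j=\Phi^{[k_{j+1}]}(Y_{j+1})$.

Let $\vartheta_j=\arg\varphi\circ\Gamma_j^{-1}$ on $X$. By (2), its fibres have diameter at most $1/j$. It has a real lift whose image is an interval of length at least $4\pi$. If two subcontinua cover $X$, one of them is mapped to an interval of length at least $2\pi$. So $X$ is indecomposable by Lemma \ref{criterion}. Lemma \ref{forward} gives the statement for all iterates.
\end{proof}

\begin{proposition}\label{two}
$F_\lambda$ has a Julia component as in Theorem \ref{main}(b).
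\end{proposition}

\begin{proof}
Let $T=\Omega\cap V$ and $U=\{z:(z/r_0)^{10}\in w_1(T)\}$. Then $U\Subset A_0$ is an annulus surrounding $0$, and $F:U\to T$ is a covering of degree $10$. Put $h=\arg(w_1/\varphi)$.

We define annuli $B_j$ and coverings $\pi_j:B_j\to T$ of degree $d_j\ge10$, starting with $B_1=U$ and $\pi_1=F$. Given $\pi_j$, use Lemma \ref{girdle} to choose $k_j\ge j$ so large that
\begin{enumerate}
\item $h$ has oscillation at least $4\pi d_j+2$ on every $k_j$-girdle;
\item the lifts of $k_j$-segments under $\pi_j$ have diameter at most $1/j$.
\end{enumerate}
Then put
\[
B_{j+1}=\pi_j^{-1}(P^{-k_j}(U)),\qquad\pi_{j+1}=F\circ P^{k_j}\circ\pi_j .
\]

The annulus $B_{j+1}\Subset B_j$ separates the ends of $B_j$. So $X=\bigcap B_j$ is a continuum with exactly two holes. By Lemma \ref{recognize} it lies in a wandering Julia component. An iterate of $F$ maps $\partial B_j$ into $K\cup\partial V$, so that component equals $X$. Each iterate $\pi_j(X)$ is essential in $T$. By Lemma \ref{forward}, all iterates of $X$ have exactly two holes, and it remains to prove that $X$ is indecomposable.

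Since $\pi_j$ has degree $d_j$, there is a continuous $\vartheta_j:B_j\to\T$ with $d_j\vartheta_j=\arg\varphi\circ\pi_j$. Its fibres in the closed annulus $\pi_j^{-1}(P^{-k_j}(A))\supset X$ are the lifts of $k_j$-segments. So $\vartheta_j$ maps $X$ onto the circle, with fibres of diameter at most $1/j$.

For $z\in B_{j+1}$ put $y=P^{k_j}(\pi_j(z))\in U$. Then $(y/r_0)^{10}=w_1(\pi_{j+1}(z))$. So, modulo $2\pi$,
\[
10\arg\varphi(y)=d_{j+1}\vartheta_j(z),\qquad10\arg y=d_{j+1}\vartheta_{j+1}(z)+h(\pi_{j+1}(z)).
\]
By \eqref{onA} there is a continuous real function $e_j$ on $B_{j+1}$, with $|e_j|\le1$, such that
\begin{equation}\label{angles}
\vartheta_j=\vartheta_{j+1}+\frac{h\circ\pi_{j+1}+e_j}{d_{j+1}}+\mathrm{const}.
\end{equation}

Suppose that two subcontinua cover $X$. For one of them, say $C$, the set $\vartheta_{j+1}(C)$ has length at least $\pi$. Fix $z_0\in C$, and let $C'$ be the component containing $z_0$ of
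\[
\{z\in C:\operatorname{dist}(\vartheta_{j+1}(z),\vartheta_{j+1}(z_0))\le1\}.
\]
By the boundary bumping theorem \cite{Na}, $C'$ contains a point where this distance equals $1$. So $\vartheta_{j+1}(C')$ is an arc of length between $1$ and $2$. Since $d_{j+1}>2\pi$, the set $\pi_{j+1}(C')$ is a $k_{j+1}$-girdle. By (1) and \eqref{angles}, $\vartheta_j$ has a real lift on $C'$ with oscillation at least $4\pi-2>2\pi$. So $\vartheta_j$ maps $C$ onto the circle, and Lemma \ref{criterion} applies.
\end{proof}

\section{A wandering component of complex type}\label{s:complex}

We now choose $\lambda$. For $j\ge1$, the index in $F_j,A_j,v_j,v_j'$ is read modulo $2$, as an element of $\{1,2\}$. All other indices are ordinary integers.

\begin{proposition}\label{parameter}
There is $\lambda\in\Lambda$ with the following property. For each $j\ge2$ there are a cell $\Psi_j$ of $F_\lambda$, a standard disc $N_{j+1}$, a closed Jordan disc $\alpha_j\subset A_j$ and an integer $k_j\ge j$, such that
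\begin{enumerate}
\item[(A)] $F_j(\alpha_j)=\Psi_j(N_{j+1})$;
\item[(B)] $P^{-k_j}(A)\cap N_{j+1}=\emptyset$;
\item[(C)] $v_j,v_j'\in\Psi_j(\tilde\alpha_{j+1})$ for some component $\tilde\alpha_{j+1}$ of $P^{-k_j}(\alpha_{j+1})$.
\end{enumerate}
\end{proposition}

\begin{proof}
A \emph{frame} with index $j$ over an open set $O\subset\Lambda$ consists of
\begin{itemize}
\item an integer $l_j$ and two distinct visible points $x_j,x_j'$ of $D_j=\Phi^{[l_j]}(\Omega)$;
\item a standard disc $N_j$ whose interior contains $\ov{D_j}$;
\item branches $\Gamma_{j,\lambda}$ of $F_\lambda$, defined on a fixed neighbourhood of $N_j$ and holomorphic in $\lambda\in O$.
\end{itemize}
Only $\Gamma_{j,\lambda}$ depends on $\lambda$. A frame determines cells $\Psi_{j,\lambda}$ and a holomorphic map $E_j:O\to\C^2$ by
\[
\Psi_{j,\lambda}=\Gamma_{j,\lambda}\circ\Phi^{[l_j]},\qquad
E_j(\lambda)=\bigl(v_j-\Gamma_{j,\lambda}(x_j),\ v_j'-\Gamma_{j,\lambda}(x_j')\bigr).
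\]
At stage $j\ge1$ we will have frames $j$ and $j+1$ over an open set $O_j$, and a point $\lambda_j\in O_j$ at which $(E_j,E_{j+1})$ vanishes and has invertible derivative. In passing to the next stage we keep the equation $E_{j+1}=0$ and move the pair $v_j,v_j'$.

\smallskip\emph{Stage $1$.}
The domain $\Phi(\Omega)$ has diameter greater than $r_0/C_0$. By Lemma \ref{girdle}(i), for large $l$ there are visible points $x,x'$ of $\Phi^{[l]}(\Omega)$ with $|\Phi(x)-\Phi(x')|>r_0/C_0$. Use these data, with $\Gamma=\Phi$, for both frames over $O_1=\Lambda$. Put
\[
\lambda_1=(\Phi(x),\Phi(x'),\Phi(x),\Phi(x')).
\]
The derivative of $(E_1,E_2)$ is the identity.

\smallskip\emph{A family of spiral cells.}
Suppose that stage $j$ has been reached. Near $\lambda_j$ put
\[
y(\lambda)=\Gamma_{j,\lambda}^{-1}(v_j),\qquad y'(\lambda)=\Gamma_{j,\lambda}^{-1}(v_j').
\]
The components of $E_j$ are $y-x_j$ and $y'-x_j'$, multiplied by non-vanishing holomorphic functions. So $(y,y',E_{j+1})$ are local coordinates at $\lambda_j$. Let $\Sigma\subset O_j$ be a small bidisc in $\{E_{j+1}=0\}$ with respect to the coordinates $(y,y')$. It is centred at $\lambda_j$, where $(y,y')=(x_j,x_j')$.

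Visible points of $D_{j+1}$ do not belong to $D_{j+1}$. So for $\lambda\in\Sigma$, the domain $\Psi_{j+1,\lambda}(\Omega)=\Gamma_{j+1,\lambda}(D_{j+1})$ contains no critical value of $F_{j+1}$. Since $\Sigma\times\Omega$ is simply connected, there is a holomorphic family of maps
\[
L_\lambda:\Omega\to A_{j+1},\qquad F_{j+1}\circ L_\lambda=\Psi_{j+1,\lambda}\qquad(\lambda\in\Sigma).
\]
By Lemma \ref{fold} these are spiral cells. Choose the lifts $L_\lambda^{[k]}$ holomorphically in $\lambda$, and put
\[
\Theta_{k,\lambda}=\Phi^{[l_j]}\circ L_\lambda^{[k]}:\Omega\to D_j .
\]

\smallskip\emph{Capturing the pair.}
The boundary of $L_{\lambda_j}^{[k]}(\Omega)$ is a $k$-girdle. By Lemma \ref{girdle}(i) it contains points $a_k,a_k'$ with
\[
\Phi^{[l_j]}(a_k)\to x_j,\qquad\Phi^{[l_j]}(a_k')\to x_j' .
\]
For each $k$, apply Lemma \ref{girdle}(i) again, now to $g=L_{\lambda_j}^{[k]}$ and the girdles of visible points of $\Phi^{[l]}(\Omega)$, $l\to\infty$. We obtain an integer $l(k)$ and visible points $z_k,z_k'$ of $\Phi^{[l(k)]}(\Omega)$ whose images under $g$ are as close to $a_k,a_k'$ as we wish. So we may arrange that
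\[
\Theta_{k,\lambda_j}(z_k)\to x_j,\qquad\Theta_{k,\lambda_j}(z_k')\to x_j' .
\]
In particular $z_k\ne z_k'$ for large $k$.

The holomorphic functions $\lambda\mapsto\Theta_{k,\lambda}(z_k)$ map $\Sigma$ into the bounded domain $D_j$, which omits $x_j$. By the theorems of Montel and Hurwitz, they converge locally uniformly to the constant $x_j$. Likewise $\Theta_{k,\lambda}(z_k')\to x_j'$. Their derivatives tend to zero. By the contraction principle, for large $k$ the system
\begin{equation}\label{system}
y-\Theta_{k,\lambda}(z_k)=0,\qquad y'-\Theta_{k,\lambda}(z_k')=0
\end{equation}
has a non-degenerate solution $\lambda_{j+1}\in\Sigma$. Fix such a $k=k_j\ge j$, large enough that (B) holds.

\smallskip\emph{The new frame.}
Put $l_{j+2}=l(k)$, $x_{j+2}=z_k$ and $x_{j+2}'=z_k'$. Choose a standard disc $N_{j+2}$ whose interior contains $\ov{D_{j+2}}$.

At $\lambda_{j+1}$, the map $\Psi_{j+1,\lambda}$ sends a slightly larger standard disc to a compact set that avoids the critical values of $F_{j+1}$. This remains true on a full neighbourhood of $\lambda_{j+1}$ in $\Lambda$. So near $N_{j+2}$, the lifts $L_\lambda$ and $L_\lambda^{[k]}$ extend holomorphically to all $\lambda$ in a small ball $O_{j+1}\Subset O_j$ around $\lambda_{j+1}$. Define
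\[
\Gamma_{j+2,\lambda}=\Psi_{j,\lambda}\circ L_\lambda^{[k]},\qquad
\alpha_{j+1}(\lambda)=L_\lambda(N_{j+2}),\qquad
\tilde\alpha_{j+1}(\lambda)=L_\lambda^{[k]}(N_{j+2}).
\]

On $\Sigma$ we have $\Gamma_{j+2,\lambda}=\Gamma_{j,\lambda}\circ\Theta_{k,\lambda}$. So there the components of $E_{j+2}$ are the left sides of \eqref{system}, multiplied by non-vanishing functions. Hence $(E_{j+1},E_{j+2})$ vanishes at $\lambda_{j+1}$ and has invertible derivative. We have reached stage $j+1$.

Condition (A) with index $j+1$ holds on $O_{j+1}$ by construction. At $\lambda_{j+1}$, the points $v_j,v_j'$ lie in the interior of $\Gamma_{j+2,\lambda}(N_{j+2})=\Psi_{j,\lambda}(\tilde\alpha_{j+1}(\lambda))$. After shrinking $O_{j+1}$, condition (C) with index $j$ therefore holds on all of $O_{j+1}$.

Since $O_{j+1}\Subset O_j$ for all $j$, the set $\bigcap O_j$ is non-empty. Any of its points has the required property.
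\end{proof}

\begin{proposition}\label{infinite}
For $\lambda$ as in Proposition \ref{parameter}, $F_\lambda$ has a Julia component as in Theorem \ref{main}(c).
\end{proposition}

\begin{proof}
Call a continuum $X\subset A_j$ \emph{$j$-good} if $0$, $\infty$ and $\alpha_j$ lie in three different holes of $X$. Such continua exist: join a circle around $0$, by an arc, to a Jordan curve closely surrounding $\alpha_j$.

\smallskip\emph{Claim. If $X$ is $(j+1)$-good, then there is a $j$-good continuum $X'$ with}
\begin{equation}\label{step}
F(X')=\Psi_j(P^{-k_j}(X)).
\end{equation}

By Lemma \ref{cover}, $Y=P^{-k_j}(X)$ is a continuum, and $K$, $\infty$ and $\tilde\alpha_{j+1}$ lie in three different holes of $Y$. By (B), $N_{j+1}$ lies in the hole containing $\infty$. The holes of $Y$ that do not contain $K$ are compactly contained in $\Omega$. The embedding $\Psi_j:\Omega\to V$ sends them to bounded holes of $\Psi_j(Y)$. Thus $\Psi_j(N_{j+1})$ and $\Psi_j(\tilde\alpha_{j+1})$ lie in two different bounded holes of $\Psi_j(Y)$.

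By (C) there is an arc $\sigma\subset\Psi_j(\tilde\alpha_{j+1})$ from $v_j$ to $v_j'$. Then $\Psi_j(Y)$ is essential in the annulus $\C\sm\sigma$, and $\Psi_j(N_{j+1})$ lies in one of its side holes. The set $F_j^{-1}(\sigma)$ is a Jordan curve separating $0$ from $\infty$. It cuts $\C^*$ into two annuli, each of which covers $\C\sm\sigma$ with degree $10$. By (A), one of them contains $\alpha_j$.

Let $X'$ be the preimage of $\Psi_j(Y)$ in that annulus. By Lemma \ref{cover}, $X'$ is a continuum that separates $0$ from $\infty$ and has $\alpha_j$ in a side hole. It lies in $A_j$ by Proposition \ref{model}(i). This proves the claim.

\smallskip
For each $m>2$, start with an $m$-good continuum and apply the claim repeatedly. We obtain $j$-good continua $X_j^m$ for $2\le j<m$. They lie in the compact set
\[
F_j^{-1}\bigl(\Psi_j(P^{-k_j}(A))\bigr)\subset A_j,
\]
which is disjoint from $\alpha_j$ by (A) and (B). Pass to a subsequence of $m$ along which each $X_j^m$ converges in the Hausdorff metric, to a continuum $X_j\subset A_j\sm\alpha_j$.

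A path that avoids $X_j$ also avoids $X_j^m$ for large $m$ in the subsequence. So $X_j$ is $j$-good. The relation \eqref{step} passes to the limit:
\[
F(X_j)=\Psi_j(P^{-k_j}(X_{j+1}))\qquad(j\ge2).
\]
Since $\Psi_j$ is a cell, the orbit of $X_2$ stays in the zones and passes in turn through
\[
P^{-k_2}(X_3),\quad X_3,\quad P^{-k_3}(X_4),\quad X_4,\quad\dots
\]
As $k_j\to\infty$, Lemma \ref{recognize} shows that $X_2$ lies in a wandering Julia component $X$.

The continuum $X_{j+1}$ has a side hole in $\Omega\sm\{\infty\}$. So by Lemma \ref{cover}, $P^{-k_j}(X_{j+1})$ has at least $2^{k_j}$ holes. The iterate of $X$ that contains it has empty interior, so that iterate also has at least $2^{k_j}$ holes. By Lemma \ref{forward}, the number of holes does not increase along the orbit of $X$. Hence every iterate of $X$ has infinitely many holes.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
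Take $\lambda$ from Proposition \ref{parameter}, and let $f$ be the rational map of degree $d$ conjugate to $F_\lambda$. Propositions \ref{one}, \ref{two} and \ref{infinite} give the three components.
\end{proof}

\section{Remarks}

Take $d=82$. Every critical value of $F_\lambda$ other than $v_1,v_1',v_2,v_2'$ either tends to $\infty$ or is one of the points $c,b,\beta$ of the invariant set $K$.

\smallskip
(1) Parts (a) and (b) need no critical point in a wandering component. Propositions \ref{one} and \ref{two} hold for every $\lambda$, including $\lambda=(r_0,-r_0,r_0,-r_0)$. For this parameter the four free critical values are poles of $F$.

\smallskip
(2) For the parameter of Proposition \ref{parameter} we have
\[
v_j,v_j'\in\Gamma_{j+2}(N_{j+2})\subset\Gamma_j(N_j).
\]
The intersection of these discs over all $j$ of one parity is a non-escaping continuum. So at most two wandering Julia components contain critical values. The bound ``at most one'' in the theorem of Cui, Peng and Tan \cite{CPT} is therefore sharp.

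\smallskip
(3) We have not tried to minimize the degree. By \cite{CPY}, part (c) cannot occur in degree three.

\end{document}
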